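\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\fn}{\mathfrak n}
\newcommand{\gep}{\varepsilon}
\newcommand{\Nv}{N^{\mathrm v}}
\newcommand{\Nh}{N^{\mathrm h}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\diam}{diam}

\title{Semiflexible self-avoiding walk: crystalline order at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a single self-avoiding chain on $\Z^2$ whose energy favours parallel strands. The family we consider contains Flory's model of polymer melting (a Hamiltonian path of a square with a penalty for each bend), the semiflexible interacting self-avoiding walk, and the walk with attraction between parallel steps. These models have long been expected to crystallize.

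We prove that they do at low temperature. The steps of a chain of length $L$ are aligned over distances of order $\sqrt L$, and the free energy has a corner as a function of a field that favours one axis. For the attraction between parallel steps we also identify the macroscopic state: the chain forms a single crystal, its orientation is chosen spontaneously, and its shape is close to a square.

As in the analysis of the partially directed polymer, we transfer the energy to the boundary of a stack of parallel stretches. The defects inside the stack interact through the requirement that the chain be connected. We control them by tiling the plane with random translates of a smallest counterexample.
\end{abstract}
\maketitle

\section{Introduction}

In 1956, Flory \cite{Fl} modelled the melting of a polymer crystal by self-avoiding chains that fill a lattice and pay a fixed energy at each bend. He predicted a low temperature phase made of parallel strands, in which one lattice direction is spontaneously selected. Such a phase is also expected for one stiff chain in a poor solvent \cite{DGO,BG}. To our knowledge, its existence has not been proved for a single chain, unless the direction is imposed from the start as in the interacting partially directed self-avoiding walk (IPDSAW).

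The purpose of this paper is to give a proof on the square lattice. Our rewriting of the energy resembles the identity on which Carmona and P\'etr\'elis \cite{CP} base their description of the IPDSAW.

\subsection{Model}
We consider two sets of trajectories. For the \emph{free chain}, $\Omega_L$ is the set of $L$-step self-avoiding walks on $\Z^2$ started at the origin. For the \emph{compact chain}, $L=N^2-1$ and $\Omega_L$ is the set of self-avoiding walks whose range is $\{0,\dots,N-1\}^2$. Statements apply to both chains unless we specify otherwise.

For $w\in\Omega_L$, let $\mathsf c(w)$ be the number of pairs of neighbouring vertices of $w$ that are not consecutive along $w$. Let $\mathsf p(w)$ be the number of pairs of steps that are opposite sides of a plaquette (a unit square), and $\mathsf b(w)$ the number of bends. The Hamiltonian is
\begin{equation}
H(w)=J_c\,\mathsf c(w)+J_p\,\mathsf p(w)-J_b\,\mathsf b(w).
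\end{equation}
The couplings are fixed and nonnegative, and we assume throughout that
\begin{equation}\label{hyp}
J_p>0\qquad\text{or}\qquad J_cJ_b>0 .
\end{equation}
Three cases are classical.
\begin{itemize}
\item \emph{Flory's model} is the compact chain with $(J_c,J_p,J_b)=(1,0,1)$. The value of $J_c$ plays no role here, since $\mathsf c$ is constant on $\Omega_L$.
\item The \emph{semiflexible interacting self-avoiding walk} \cite{DGO,BG} is the free chain with $J_c,J_b>0$ and $J_p=0$.
\item The \emph{parallel step model} \cite{KOP,PT,HH} is the free chain with $(J_c,J_p,J_b)=(0,1,0)$.
\end{itemize}
Let $\Nv$ and $\Nh$ count the vertical and horizontal steps. The order parameter is $m=\Nv-\Nh$. For $\beta>0$ and $h\in\mathbb R$ we set
\begin{equation}
Z_{L,\beta}(h)=\sum_{w\in\Omega_L}e^{\beta H(w)+h\,m(w)},\qquad Z_{L,\beta}=Z_{L,\beta}(0),\qquad P_{L,\beta}(w)=\frac{e^{\beta H(w)}}{Z_{L,\beta}} .
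\end{equation}

\subsection{Boundary representation and excess partition function}
Each step has two sides, one for each plaquette that contains it. A side is \emph{exposed} if the opposite edge of that plaquette is not a step. Let $\mathsf x(w)$ be the number of exposed sides, and $|\partial w|$ the number of lattice edges with exactly one end on $w$. Counting the edges at each vertex and the sides of each step gives $\mathsf c=L+2-\frac12|\partial w|$ and $\mathsf p=L-\frac12\mathsf x$. Therefore
\begin{equation}\label{rep}
H(w)=(J_c+J_p)L+2J_c-\cE(w),\qquad \cE(w):=\tfrac{J_c}{2}\,|\partial w|+\tfrac{J_p}{2}\,\mathsf x(w)+J_b\,\mathsf b(w).
\end{equation}
We will work with the excess partition function $\widetilde Z_{L,\beta}=\sum_{w}e^{-\beta\cE(w)}$. Its restriction to an event $A$ is denoted by $\widetilde Z_{L,\beta}(A)$.

Suppose that $w$ is partially directed, with vertical stretches $l_1,\dots,l_n$ and $l_0=l_{n+1}=0$. Then $\mathsf x$ equals $\sum_i|l_i+l_{i+1}|$ plus twice the number of horizontal steps, and \eqref{rep} reduces to the identity of \cite{NP} and \cite[Section 3.1]{CP}. That identity turns the collapsed polymer into a stack of parallel stretches whose weight is carried by its boundary, while $L$ acts as a prescribed area.

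For undirected chains, two difficulties appear. Stacks of both orientations may coexist. Moreover, each stack contains a positive density of defects, and these are subject to a nonlocal constraint, since the result must be one chain.

\section{Main results}
The constants $c,C>0$ depend only on the couplings and may change from line to line. An event holds \emph{with high probability} if its $P_{L,\beta}$-probability tends to $1$ as $L\to\infty$. We set
\begin{equation}
e_0=2J_p+4J_b,\qquad e_1=2(J_c+J_p+J_b),\qquad \gep=e^{-\beta e_0}.
\end{equation}

\subsection{Free energy and orientational order}

\begin{theorem}[Asymptotics of the partition function]\label{T1}
Let $\delta>0$. For $\beta$ large enough, there exists $f(\beta)$, with $0\le f(\beta)-\beta(J_c+J_p)\le C\gep$, such that
\begin{enumerate}[(1)]
\item for $L$ large enough,
\[e^{f(\beta)L-C\beta\sqrt L}\le Z_{L,\beta}\le e^{f(\beta)L-c\beta\sqrt L},\]
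\item for every $h\in\mathbb R$,
\[\liminf_{L\to\infty}\frac1L\log Z_{L,\beta}(h)\ge f(\beta)+(1-\delta)|h| .\]
\end{enumerate}
\end{theorem}

By (2), every limit point of the free energy has a corner at $h=0$. This is a first order transition between the vertical and the horizontal crystal. The next theorem describes the order at $h=0$. For a square $Q$, let $m_Q$ be the number of vertical steps starting in $Q$ minus the number of horizontal ones.

\begin{theorem}[Long-range order]\label{T2}
For every $\delta>0$ there exists $\rho>0$ such that the following holds for $\beta$ large enough. Partition $\Z^2$ into squares $Q$ of side $\lfloor\rho\sqrt L\rfloor$. Then, with high probability,
\[\diam w\le C\sqrt L\qquad\text{and}\qquad \sum_Q|m_Q(w)|\ge(1-\delta)L .\]
\end{theorem}

\subsection{Shape of the crystal}

\begin{theorem}[Single crystal]\label{T3}
Consider the parallel step model and let $\delta>0$. For $\beta$ large enough, with high probability, $|m(w)|\ge(1-\delta)L$ and both sides of the smallest lattice rectangle containing $w$ have length in $[(1-\delta)\sqrt L,(1+\delta)\sqrt L]$.
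\end{theorem}

By symmetry, each of the two orientations then occurs with probability tending to $1/2$.

\begin{remark}
Theorem \ref{T2} allows several macroscopic grains. For Flory's model, a comparison of ground state energies cannot exclude them. Indeed, the zigzag path and the square spiral both fill the square with $2N-2$ bends, and the spiral has $m=O(N)$.
\end{remark}

\subsection{Discussion and open problems}
Flory's approximation predicts perfect order below the melting point. Gujrati and Goldstein \cite{GG} disproved this by counting defects, which leaves open whether any order survives. Saleur \cite{Sa} and Jacobsen and Kondev \cite{JK} studied the melting of the square lattice model by nonrigorous methods. For the free chain, the evidence for a crystalline phase comes from mean field theory \cite{DGO} and from simulations \cite{BG,KOP}.

The closest rigorous results that we know of are of two kinds. For a single chain, the collapsed phase is understood in the IPDSAW \cite{NP,CNP,CP}. P\'etr\'elis and Torri \cite{PT} proved a collapse transition for the prudent walk with attraction between parallel steps. They left the self-avoiding case open, and showed that its free energy always exceeds the saturated value. Hammond and Helmuth \cite{HH} treated that model at weak attraction. On the other hand, orientational order is known for gases of finite molecules, such as interacting dimers \cite{HL,JL} and long rods \cite{DG}, which have no connectivity constraint.

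This constraint is the obstacle to a Peierls argument, because erasing or rotating a domain breaks the chain. The smallest defects have activity $\gep$ and change the connectivity, so they are not dilute at distances of order $1/\gep$. We use no expansion for them. Instead, we show that at the right chemical potential the partition function of the crystal in an \emph{arbitrary} domain is at most exponential in its perimeter, at a rate which is bounded in $\beta$. If a domain violated this bound, many copies of it could be sewn into one chain of too large a weight. The seams are cheap because each reconnection can be made at about $1/\gep$ different heights, which compensates its energy.

Several ingredients are borrowed. The contours and the induction on the domain follow Pirogov--Sinai theory \cite{Za,FV}. The tiling is Matheron's dead leaves model \cite{BGR}. Random orders and geometric radii are familiar from randomized graph decompositions \cite{CKR,LS}. The entropy bound for a partly hidden copy is the argument behind Shearer's inequality \cite{CGFS}. Merging polygons across a plaquette is a standard operation, see e.g.\ \cite{DKY}.

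\subsubsection*{Open problems}
\begin{itemize}
\item Prove crystalline order in dimension $d\ge3$. Our treatment of long thin contours is two-dimensional.
\item Determine the number of grains when $J_p=0$.
\item Locate the melting transition in $\beta$ and find its order. We only treat large $\beta$.
\end{itemize}

\section{Preparation}\label{prep}
From now on $\beta$ is large, and
\begin{equation}
M=\lceil1/\gep\rceil,\qquad \ell=M/\sqrt\beta .
\end{equation}
Distances are taken in the supremum norm, and $Q_r(u)$ is the ball of radius $r$ around $u$. Two vertices are \emph{neighbours} if a lattice edge joins them, and \emph{$*$-neighbours} if they are at distance $1$. We write $\Ent$ for the Shannon entropy. We will often use the Gibbs inequality: if $X$ takes finitely many values, then for every function $V$,
\begin{equation}\label{gibbs}
\Ent(X)-\bE[V(X)]\le\log\sum_xe^{-V(x)},
\end{equation}
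with equality when the law of $X$ is proportional to $e^{-V}$.

\subsection{Contours}
The \emph{ground states} are the empty set $\sigma^0$, the set $\sigma^1$ of all vertical edges and the set $\sigma^2$ of all horizontal edges. A \emph{configuration} is a set $\sigma$ of edges that differs from a ground state in finitely many places, contains no $4$-cycle, and has all degrees at most $2$. Vertices of degree $0$ are \emph{vacant} and the others are \emph{occupied}. Vertices of degree $1$ are \emph{endpoints}, and we allow at most two of them.

The energy $\cE(\sigma)$ is defined as in \eqref{rep}. It is a sum over three kinds of \emph{flaws}: lattice edges with exactly one occupied end, exposed sides, and bends. These involve, respectively, the two ends of the edge, the four corners of the plaquette, and the bending vertex. Let $B_0$ consist of the endpoints and of the vertices involved in a flaw of positive cost. Let $B$ be the set of vertices within distance $3$ of $B_0$.

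\begin{lemma}\label{label}
If $u\notin B$, then $\sigma$ coincides with a ground state $\sigma^i$ on the edges of $Q_2(u)$. We call $i$ the label of $u$.
\end{lemma}
\begin{proof}
Suppose first that $J_p>0$. In $Q_3(u)$, each row of vertical edges is full or empty, and so is each column of horizontal edges. A full row and a full column would form a $4$-cycle, so only one direction is present. As there is no endpoint, either no edge is present or all edges of that direction are.

Suppose next that $J_cJ_b>0$. Then the vertices of $Q_3(u)$ are all vacant, or all occupied without a bend. In the second case, neighbouring vertices are crossed in the same direction.
\end{proof}

A \emph{contour} $\Gamma$ is a $*$-connected component of $B$, together with the restriction of $\sigma$ to the edges touching it. We write $|\Gamma|$ for its number of vertices and $\cE(\Gamma)$ for the cost of its flaws. Its \emph{hull} $\bar\Gamma$ is the complement of the unbounded component of $\Gamma^c$, so that $\diam\bar\Gamma\le|\Gamma|$ and $|\bar\Gamma|\le|\Gamma|^2$. At most $C^s$ contours of size $s$ contain a given vertex. We call $\Gamma$ \emph{small} if $|\Gamma|\le\ell$, and \emph{large} otherwise.

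We use the usual topological facts, see \cite[Chapter 7]{FV} and \cite{Ti}. Two hulls are nested or at distance at least $2$. In each component of $\Gamma^c$, the $*$-neighbours of $\Gamma$ form a connected set and hence share a label. The label in the unbounded component is the \emph{outer label} of $\Gamma$. A configuration is determined by its contours and its ground state at infinity. Finally:
\begin{equation}\label{topo}
\begin{minipage}{0.85\textwidth}
if $O$ is finite and connected, then in each $*$-component of $O^c$ the neighbours of $O$ form a $*$-connected set.
\end{minipage}
\end{equation}
To \emph{erase} a contour whose hull contains no endpoint is to replace $\sigma$, on the edges touching the hull, by the ground state of the outer label. This removes the contours inside the hull and leaves the other ones unchanged.

\begin{lemma}
Every contour satisfies $c|\Gamma|-C\le\cE(\Gamma)\le C|\Gamma|$. If $\Gamma$ contains no endpoint, then $\cE(\Gamma)\ge\max(e_0,c|\Gamma|)$.
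\end{lemma}
\begin{proof}
Only the bound by $e_0$ is not immediate from the definition of $B$. Fill the components of $\Gamma^c$ with ground states according to their labels. This gives a configuration $\sigma$ without endpoints whose only contour is $\Gamma$. It suffices to find four bends and four exposed sides in $\sigma$.

If the outer label is $0$, then $\sigma$ is finite and contains a cycle, and the claim is clear. Otherwise we may assume that it is $1$. The symmetric difference of $\sigma$ and $\sigma^1$ is finite, nonempty and has even degrees, so it contains a cycle. Hence $\sigma$ has horizontal stretches at two different heights, and each has a bend at both ends. A column containing a horizontal edge has two exposed sides, and so does a row with a missing vertical edge.
\end{proof}

Consequently there is a constant $k_0$ such that, for contours without endpoints,
\begin{equation}\label{pei}
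e^{-\beta\cE(\Gamma)}\le\gep,\qquad\text{and}\qquad e^{-\beta\cE(\Gamma)}\le\gep\, e^{-c\beta|\Gamma|}\quad\text{if }|\Gamma|\ge k_0 .
\end{equation}
Summing over all families $\cF$ of such contours contained in a finite set $V$, we obtain
\begin{equation}\label{gas}
\sum_{\cF}\prod_{\Gamma\in\cF}e^{-\beta\cE(\Gamma)+|\Gamma|}\le\exp\Big(|V|\sum_{\Gamma\ni0}e^{-\beta\cE(\Gamma)+|\Gamma|}\Big)\le e^{C\gep|V|}.
\end{equation}

\subsection{Flips}\label{flips}
Suppose that a plaquette has both its vertical edges in $\sigma$ and neither of its horizontal ones. To \emph{flip} it is to exchange the two pairs. A flip preserves all degrees and creates at most four bends. It adds at most two exposed sides in one row and two in one column. Thus it increases $\cE$ by at most $e_0$. If the two vertical edges lie in different components, one of which is a cycle, the flip merges these components.

A plaquette is \emph{even} if the coordinates of its lower left corner have an even sum. Distinct even plaquettes share no edge, so they can be flipped independently of each other.

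\subsection{The crystal in a finite domain}
For a finite set $D\subset\Z^2$, define a graph $G(\sigma,D)$ as follows. Its vertices are the occupied vertices and those of $D^c$. Its edges are those of $\sigma$ and all pairs of $*$-neighbours in $D^c$. Let $\cC(D)$ be the set of configurations $\sigma$ such that
\begin{itemize}
\item $\sigma$ equals $\sigma^1$ at infinity and has no endpoint,
\item all the hulls of its contours lie in $D$,
\item $G(\sigma,D)$ is connected.
\end{itemize}
For the compact chain we also require that no vertex be vacant. With $|\sigma|_D$ the number of occupied vertices in $D$, we set
\begin{equation}
\Xi_\lambda(D)=\sum_{\sigma\in\cC(D)}e^{-\beta\cE(\sigma)-\lambda|\sigma|_D}.
\end{equation}
Let $\fn(D)$ be the least number of squares of side $M$ needed to cover the midpoints of the edges between $D$ and $D^c$. Note that $\fn(\Gamma)\le C(1+|\Gamma|/M)$ for every contour. The central quantity of the proof is
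\begin{equation}\label{lstar}
\lambda_*=\inf\big\{\lambda\colon\ \Xi_\lambda(D)\le e^{KM\fn(D)}\ \text{ for every finite }D\big\}.
\end{equation}
Here $K$ is a constant depending only on the couplings, which will be chosen after \eqref{choice}. In Sections \ref{prep} and \ref{lower} the constants $c,C$ do not depend on $K$, and only the threshold for $\beta$ does. Since $\sigma^1\in\cC(D)$, large squares violate the inequality in \eqref{lstar} when $\lambda<0$. Hence $\lambda_*\ge0$.

Let $\sigma$ belong to $\cC(D)$ or to $\Omega_L$. In the second case we put $D=\Z^2$ and $\fn(D)=0$. A family $\cF$ of contours of $\sigma$ is \emph{closed} if it contains every contour whose hull contains an endpoint or a member of $\cF$. Erasing the other contours gives a configuration $\hat\sigma$ determined by $\cF$. For $i\in\{1,2\}$, let $D_i$ be the set of vertices of $D$ that lie outside the contours of $\cF$ and have label $i$ in $\hat\sigma$. Then
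\begin{equation}\label{cov}
\fn(D_1)+\fn(D_2)\le\fn(D)+C\sum_{\Gamma\in\cF}(1+|\Gamma|/M).
\end{equation}

\begin{lemma}\label{dec}
Let $\lambda\ge-1$ and let $D_2'$ be the image of $D_2$ by a quarter turn. The sum of $e^{-\beta\cE(\sigma)-\lambda|\sigma|_D}$ over those $\sigma$ that admit $\cF$ as a closed family is at most
\[\Xi_\lambda(D_1)\,\Xi_\lambda(D_2')\prod_{\Gamma\in\cF}e^{-\beta\cE(\Gamma)+|\Gamma|}.\]
\end{lemma}
\begin{proof}
Consider the maximal hulls among the contours not in $\cF$. None has outer label $0$. Indeed, it would contain an occupied vertex and be surrounded by vacant ones. It would then contain the whole walk with its endpoints, or disconnect $G(\sigma,D)$.

Let $\sigma_i$ be obtained from $\sigma^i$ by inserting the contents of the maximal hulls with outer label $i$. These hulls lie in $D_i$, and $\sigma_i$ agrees with $\sigma$ on the edges touching $D_i$. So every edge of the connected graph $\sigma$, or $G(\sigma,D)$, is an edge of $G(\sigma_i,D_i)$. If $D_i\neq\emptyset$, each $*$-component of $D_i^c$ contains a neighbour of $D_i$, and this neighbour is occupied in $\sigma$ by Lemma \ref{label}. Therefore $G(\sigma_i,D_i)$ is connected.

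Thus $\sigma_1\in\cC(D_1)$, and $\sigma_2$ belongs to $\cC(D_2')$ after a quarter turn. The triple $(\cF,\sigma_1,\sigma_2)$ determines $\sigma$, and the energies and the numbers of occupied vertices add up.
\end{proof}

\subsection{Minimal domains}
Let $\lambda\ge-\gep$. A finite set $D$ is \emph{minimal} at $\lambda$ if $\Xi_\lambda(D)>e^{KM\fn(D)}$ and $|D|$ is as small as possible. We then let $\nu$ be the Gibbs measure on $\cC(D)$ with partition function $\Xi_\lambda(D)$. A contour is \emph{outermost} if it lies in the hull of no other contour. Let $p_\Gamma$ be the $\nu$-probability that $\Gamma$ is present and outermost.

\begin{lemma}\label{min}
If $D$ is minimal at $\lambda\ge-\gep$, then
\begin{enumerate}[(1)]
\item $p_\Gamma\le e^{-c\beta|\Gamma|}$ for every large contour $\Gamma$,
\item $\sum_\Gamma|\bar\Gamma|\,p_\Gamma\le C|D|/\sqrt\beta$,
\item $\lambda\le C\gep$.
\end{enumerate}
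\end{lemma}
\begin{proof}
Apply Lemma \ref{dec} to $\cF=\{\Gamma\}$. The sets $D_1$ and $D_2'$ are smaller than $D$, so they satisfy the inequality in \eqref{lstar}. By \eqref{cov},
\[p_\Gamma\le\frac{e^{KM\fn(D)}}{\Xi_\lambda(D)}\,e^{-\beta\cE(\Gamma)+|\Gamma|+CK(M+|\Gamma|)}.\]
The ratio is less than $1$, and $M\le\sqrt\beta\,|\Gamma|$ when $\Gamma$ is large. This gives (1).

Let $s(\sigma)$ be the total size of the contours of $\sigma$. By \eqref{gibbs} and \eqref{gas}, we have $\Ent(\nu)-\beta\nu[\cE]+\nu[s]\le C\gep|D|$. On the other hand, $\Ent(\nu)-\beta\nu[\cE]-\lambda\nu[|\sigma|_D]=\log\Xi_\lambda(D)>0$. Hence
\begin{equation}\label{eq:s}
\nu[s]+\lambda\,\nu[|\sigma|_D]\le C\gep|D| .
\end{equation}
As $\lambda\ge-\gep$, we get $\nu[s]\le C\gep|D|$. Small contours therefore contribute at most $\ell\,\nu[s]\le C|D|/\sqrt\beta$ to the sum in (2). Large ones are handled by (1). Vacant vertices lie in hulls, so (2) gives $\nu[|\sigma|_D]\ge|D|/2$. Now (3) follows from \eqref{eq:s}.
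\end{proof}

By (3), we have $0\le\lambda_*\le C\gep$. By monotonicity and continuity in $\lambda$,
\begin{equation}\label{key}
\Xi_{\lambda_*}(D)\le e^{KM\fn(D)}\qquad\text{for every finite }D .
\end{equation}

\section{Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}}

\subsection{Outline of the proof}
Call a contour of $w\in\Omega_L$ \emph{explicit} if its diameter is at least $\log^2L$ or if its hull contains an endpoint. The explicit contours form a closed family. Let $\hat w$ be obtained by erasing the other ones, so that $\cE(\hat w)$ is the energy of the explicit contours. The theorems rest on the two following bounds, valid for $L\ge L_0(\beta)$.

\begin{proposition}\label{up}
For every $t\ge0$,
\[\widetilde Z_{L,\beta}\big(\cE(\hat w)\ge t\big)\le\exp\big(\lambda_*L-(\beta-C)\,t+\log^5L\big).\]
\end{proposition}

\begin{proposition}\label{low}
With $\delta_\beta=C\beta^{-1/10}$,
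\[\widetilde Z_{L,\beta}\big(\Nh\le\delta_\beta L\big)\ge\exp\big(\lambda_*L-(1+\delta_\beta)\,\beta e_1\sqrt L\big).\]
\end{proposition}

Proposition \ref{up} follows quickly from \eqref{key}. Proposition \ref{low} says that $\lambda_*$ is the true excess free energy. It is the main difficulty, and it is proved in Section \ref{lower}. In the present section we prove Proposition \ref{up} and then derive the theorems subject to Proposition \ref{low}.

\subsection{Proof of Proposition \ref{up}}
By Lemma \ref{dec}, \eqref{cov} and \eqref{key}, the walks that admit $\cF$ as a closed family contribute to $\widetilde Z_{L,\beta}$ at most
\begin{equation}\label{fam}
e^{\lambda_*(L+1)}\prod_{\Gamma\in\cF}e^{-\beta\cE(\Gamma)+C(M+|\Gamma|)} .
\end{equation}
Take for $\cF$ the explicit family, and let $C_1$ be a large constant. On the event $\cE(\hat w)\ge t$ we bound $e^{-\beta\cE(\hat w)}$ by $e^{-(\beta-C_1)t}e^{-C_1\cE(\hat w)}$. It remains to sum $\prod_\Gamma e^{-C_1\cE(\Gamma)+C(M+|\Gamma|)}$ over $\cF$.

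For $C_1$ large, the sum of these factors over all single contours of diameter at least $\log^2L$ near the walk is at most $C e^{CM}L^2\sum_{s\ge\log^2L}e^{-s}\le1$. Families of such contours therefore contribute a factor at most $e$. The other explicit contours lie in two boxes of side $3\log^2L$ around the endpoints. They contribute at most $CL^4e^{CM\log^4L}$. This proves the proposition.\qed

\subsection{Proof of Theorem \ref{T1}}
One explicit contour has the whole of $w$ in its hull. Hence
\begin{equation}\label{diam}
\sqrt L-1\le\diam w\le C\cE(\hat w)+C .
\end{equation}
So $\cE(\hat w)\ge c\sqrt L$ for large $L$, and Proposition \ref{up} gives
\begin{equation}\label{upz}
\widetilde Z_{L,\beta}\le e^{\lambda_*L-c\beta\sqrt L}.
\end{equation}
Together with Proposition \ref{low} and \eqref{rep}, this proves (1) with $f(\beta)=\beta(J_c+J_p)+\lambda_*$. For $h\ge0$, claim (2) follows from Proposition \ref{low}, because $m\ge(1-2\delta_\beta)L$ on the event $\Nh\le\delta_\beta L$. The case $h<0$ follows by exchanging the axes.\qed

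\subsection{Proof of Theorem \ref{T2}}
We first show that a typical walk is close to $\hat w$.

\begin{lemma}\label{typ}
With high probability, $\cE(\hat w)\le(1+C\beta^{-1/10})\,e_1\sqrt L$, and the erased hulls cover at most $CL/\sqrt\beta$ vertices.
\end{lemma}
\begin{proof}
The first claim follows by comparing Propositions \ref{up} and \ref{low}. By \eqref{diam}, we may then assume that all contours lie in a fixed box of area $CL$.

At most two contours contain an endpoint. So \eqref{gas} shows that the sum of $e^{-\beta\cE(w)+s(w)}$ over the walks in this box is at most $CL^2e^{C\gep L}$. Since $\widetilde Z_{L,\beta}\ge e^{-C\beta\sqrt L}$, we have $s(w)\le C\gep L$ with high probability. The hulls of small contours then cover at most $\ell\,s(w)\le CL/\sqrt\beta$ vertices.

Suppose now that the maximal erased hulls of large contours cover more than $L/\sqrt\beta$ vertices. Then for some size $j\in(\ell,C\log^4L]$, at least $k=\lceil L/(\sqrt\beta\,j^4)\rceil$ of these contours have size $j$. Adding $k$ of them to the explicit family gives a closed family, to which \eqref{fam} applies. Recall that $M\le\sqrt\beta\,j$. Summing as in the proof of Proposition \ref{up}, we bound the weight of these walks by
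\[e^{\lambda_*L+\log^5L}\,\frac{(CL\,e^{-c\beta j})^k}{k!}\le e^{\lambda_*L+\log^5L}\big(C\sqrt\beta\,j^4e^{-c\beta j}\big)^k\le e^{\lambda_*L+\log^5L-k}.\]
As $k\ge L/\log^{17}L$, the sum over $j$ is negligible compared with Proposition \ref{low}.
\end{proof}

The bound on the diameter follows from \eqref{diam}. Put $n=\lfloor\rho\sqrt L\rfloor$, and work on the event of Lemma \ref{typ}. The explicit contours have total size at most $C\sqrt L$. The union $R$ of the hulls of all contours of size at most $n$ therefore satisfies $|R|\le CL/\sqrt\beta+Cn\sqrt L$.

A contour of size $j>n$ is explicit, and it meets at most $Cj/n$ squares of the partition. These squares cover at most $Cn\sqrt L$ vertices in total. In any other square $Q$, all vertices outside $R$ have the same label. Indeed, a path in $Q$ has the same label just before it enters a maximal hull of $R$ and just after it leaves. Hence $\sum_Q|m_Q|\ge(1-C\rho-C/\sqrt\beta)L$, which proves Theorem \ref{T2}.\qed

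\subsection{Proof of Theorem \ref{T3}}
Here $\cE=\mathsf x/2$ and $e_1=2$. Put $\eta=\beta^{-1/10}$. On the event of Lemma \ref{typ} we have $\mathsf x(\hat w)\le4(1+C\eta)\sqrt L$. Let $A_1$ and $A_2$ be the sets of vertices through which $\hat w$ goes straight vertically and horizontally. They contain the erased hulls, and $|A_1|+|A_2|\ge L-C\sqrt L$. They lie in the smallest rectangle containing $w$. Say that this rectangle has $n_1$ columns and $n_2$ rows, so that $n_1n_2\ge L$.

A \emph{run} is a maximal vertical stack of horizontal edges of $\hat w$. It has two exposed sides and touches two columns. So the number of exposed sides of horizontal edges equals the sum, over all columns, of the number of runs touching the column. Consider a column of the rectangle that is not extremal and contains no endpoint.
\begin{itemize}
\item If it meets $A_1$ at $u$, the vertical stretch through $u$ ends at two bends. This gives one run above $u$ and one below.
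\item If it meets $A_2$, there is a run on each side.
\item If it meets both, it touches at least three runs. The two runs at a vertex of $A_2$ lie on one side of $u$, and there is a third run on the other side.
\item If it meets neither, it meets no erased hull. The walk crosses the column, so it has a horizontal step touching it on each side. These steps belong to $\hat w$, which gives two runs.
\end{itemize}
The same holds for rows. Let $n'$ be the number of rows and columns that meet both $A_1$ and $A_2$. We obtain
\[2(n_1+n_2)+n'-C\le\mathsf x(\hat w)\le4(1+C\eta)\sqrt L .\]
Since $n_1n_2\ge L$, it follows that $|n_i-\sqrt L|\le C\sqrt{\eta L}$, $n_1n_2\le(1+C\eta)L$ and $n'\le C\eta\sqrt L$.

Give each remaining row and column a type $i\in\{1,2\}$ such that it avoids $A_{3-i}$. Let $x_i$ and $y_i$ be the proportions of columns and of rows of type $i$. A row and a column of different types cross outside $A_1\cup A_2$, so $x_1y_2+x_2y_1\le C\eta$. Also, $x_1+x_2$ and $y_1+y_2$ are at least $1-C\eta$. If $x_1\ge x_2$, say, we find successively $y_2\le C\eta$, $y_1\ge1-C\eta$ and $x_2\le C\eta$. Hence $|A_2|\le C\eta L$. By Lemma \ref{typ}, $\Nv(w)\ge(1-C\eta)L$, and the proof is complete.\qed

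\section{Proof of Proposition \ref{low}}\label{lower}
Let $\Lambda'=\{0,\dots,N-1\}^2$. The \emph{zigzag} is the walk from the origin that runs through the columns of $\Lambda'$ alternately upwards and downwards. Its energy is at most $e_1N$. Let $\cW_N$ be the set of self-avoiding walks in $\Lambda'$ with the same endpoints as the zigzag. For the compact chain we also require that they fill $\Lambda'$. We write $|w|$ for the number of vertices of $w$, and $\Delta(w)=N^2-\Nv(w)$.

\begin{proposition}\label{sq}
Let $N\ge N_0(\beta)$ and $\lambda\in[-\gep,\lambda_*)$. With $\gamma=\beta^{5/4}/N$,
\[\sum_{w\in\cW_N}e^{-\beta\cE(w)-\lambda|w|-\gamma\Delta(w)}\ge\exp\big(-\beta e_1N-C\beta^{3/4}N\big).\]
\end{proposition}

We prove this in Sections \ref{loc} and \ref{sew}, and deduce Proposition \ref{low} in Section \ref{len}.

\subsection{Preparations}\label{loc}
Since $\lambda<\lambda_*$, there is a minimal domain $D$ at $\lambda$. We fix it, with its measure $\nu$. Order arbitrarily the finite set $\cG$ of contours with $p_\Gamma>0$. For $\Gamma\in\cG$, let $Y_\Gamma$ be the indicator that $\Gamma$ is present and outermost.

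If $Y_\Gamma=1$, let $X_\Gamma$ be the configuration in $\bar\Gamma$. Let $U_\Gamma$ be $\beta$ times the energy of $X_\Gamma$, minus $\lambda$ times its number of vacant vertices. If $Y_\Gamma=0$, put $X_\Gamma=\emptyset$ and $U_\Gamma=0$. We define
\begin{equation}
\varphi_\Gamma=\Ent\big(X_\Gamma\mid X_{\Gamma'},\,\Gamma'<\Gamma\big)-\nu[U_\Gamma],\qquad
\chi_\Gamma=\Ent(Y_\Gamma)+\beta e_0|\Gamma|\,p_\Gamma .
\end{equation}
The variables $X_\Gamma$ determine the configuration. The chain rule therefore gives
\begin{equation}\label{sumphi}
\sum_{\Gamma\in\cG}\varphi_\Gamma=\log\Xi_\lambda(D)+\lambda|D|>KM\fn(D)+\lambda|D| .
\end{equation}
Since conditioning reduces entropy, for every $\cG'\subset\cG$,
\begin{equation}\label{shearer}
\Ent\big((X_\Gamma)_{\Gamma\in\cG'}\big)-\sum_{\Gamma\in\cG'}\nu[U_\Gamma]\ge\sum_{\Gamma\in\cG'}\varphi_\Gamma .
\end{equation}
Thus $\varphi_\Gamma$ is the share of $\Gamma$ in the free energy. The quantity $\chi_\Gamma$ will be the price of cutting through $\Gamma$.

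\begin{lemma}\label{loss}
There is a translation invariant function $u\ge0$ on contours, with $\sum_{\Gamma\ni0}|\Gamma|^4u(\Gamma)\le C\gep$, such that for $\Gamma\in\cG$,
\[\varphi_\Gamma+\frac{|\Gamma|}{M}\,\chi_\Gamma\le u(\Gamma)\quad\text{if $\Gamma$ is small},\qquad \max(\varphi_\Gamma,\chi_\Gamma)\le u(\Gamma)\quad\text{if $\Gamma$ is large}.\]
\end{lemma}
\begin{proof}
Let $\Gamma$ be small. Inequality \eqref{gibbs}, applied to $Y_\Gamma$ with $V(y)=\beta\cE(\Gamma)y$, gives $\chi_\Gamma\le C\beta|\Gamma|p_\Gamma+e^{-\beta\cE(\Gamma)}$. Put $\theta=C\beta|\Gamma|^2/M$, with the same $C$. We apply \eqref{gibbs} to $X_\Gamma$ with $V=U_\Gamma-\theta Y_\Gamma$, and we sum over the contours inside $\bar\Gamma$ by \eqref{gas}. As $\lambda\le C\gep$, we obtain
\[\varphi_\Gamma+\theta p_\Gamma\le e^{\theta-\beta\cE(\Gamma)+C\gep|\bar\Gamma|}\le e^{\theta-\beta\cE(\Gamma)+|\Gamma|}.\]
In the last step we used $|\bar\Gamma|\le\ell|\Gamma|$. So we can take $u(\Gamma)=2e^{\theta-\beta\cE(\Gamma)+|\Gamma|}$. We have $\theta\le1$ if $|\Gamma|<k_0$, and $\theta\le C\sqrt\beta\,|\Gamma|$ for every small contour. By \eqref{pei}, small contours contribute at most $C\gep$ to the sum.

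Let $\Gamma$ be large. The variable $X_\Gamma$ takes at most $C^{|\bar\Gamma|}$ values, and $-U_\Gamma\le|\bar\Gamma|Y_\Gamma$. So $\varphi_\Gamma$ and $\chi_\Gamma$ are at most $C\beta|\Gamma|^2\sqrt{p_\Gamma}$. By Lemma \ref{min}(1), we can take $u(\Gamma)=e^{-c\beta|\Gamma|}$ with a smaller $c$. These contours contribute at most $\gep$, since $|\Gamma|>\ell$.
\end{proof}

\subsection{Proof of Proposition \ref{sq}}\label{sew}
We build a random element of $\cW_N$ out of independent samples of $\nu$, and we use it as a trial law in \eqref{gibbs}. Let $\Lambda$ be the square such that $\Lambda'=\Lambda+Q_{M+2}(0)$, and put $\Lambda''=\Lambda+Q_M(0)$.

\subsubsection*{Step 1: a random mosaic}
Give independent uniform ranks in $[0,1]$ to the translates $D+v$, $v\in\Z^2$. The \emph{owner} of a vertex is the index $v$ of the translate of lowest rank that contains it. Each of the $|D|$ candidates is equally likely. Let $T_v$ be the set of vertices of $\Lambda$ owned by $v$.

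The \emph{seam} $S$ consists of the vertices of $\Lambda$ that have a neighbour outside $\Lambda$ or a neighbour with another owner. Independently of the ranks, draw an integer $r\ge M$ with $\bP(r\ge M+k)=(1-1/M)^k$, and set
\[W=\Lambda''\cap\bigcup_{s\in S}Q_r(s).\]
Then $W\supset\Lambda''\setminus\Lambda$. Moreover,
\begin{equation}\label{deep}
x\in T_v\setminus W\quad\Longrightarrow\quad Q_r(x)\subset T_v .
\end{equation}
We call the ranks and $r$ the \emph{geometry}, and write $\bE$ for the average over it.

A box $Q_{r+1}(x)$ has a single owner as soon as the translate of lowest rank among those that meet it also contains it. At least $|D|$ translates meet the box. At most $Cr^2\fn(D)$ meet it without containing it, since one of their boundary edges must then lie in the box. Also, at most $CNr$ vertices of $\Lambda''$ are within distance $r$ of the boundary of $\Lambda$. As $\bE[r^2]\le CM^2$, we get
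\begin{equation}\label{EW}
\bE|W|\le C\Big(M^2\fn(D)\frac{|\Lambda|}{|D|}+MN\Big).
\end{equation}

Choose a root vertex in each contour, in a translation covariant way. A pair $(v,\Gamma)\in\Z^2\times\cG$ is called
\begin{itemize}
\item \emph{rooted} if the root of $\Gamma+v$ lies in $T_v$,
\item \emph{kept} if $\bar\Gamma+v\subset T_v\setminus W$,
\item \emph{cut} if $\bar\Gamma+v$ meets $T_v\setminus W$ and the pair is not kept.
\end{itemize}
These notions depend only on the geometry. Hulls are $*$-connected. So by \eqref{deep}, the hull meets $W$ whenever the pair is cut, or is rooted but not kept. Kept pairs are rooted, and so are cut pairs with $\Gamma$ small.

\subsubsection*{Step 2: assembling the copies}
Fix the geometry. Let $\sigma_v$, $v\in\Z^2$, be independent samples of $\nu$, with $\sigma_v$ translated by $v$. Denote by $X_{v,\Gamma}$, $Y_{v,\Gamma}$, $U_{v,\Gamma}$ the associated variables. A pair is \emph{present} if $Y_{v,\Gamma}=1$.

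Start from the zigzag, and insert $X_{v,\Gamma}$ in $\bar\Gamma+v$ for every present kept pair. These hulls lie in $\Lambda$ and are at distance at least $2$ from each other. The result $\omega$ therefore consists of one path, with the endpoints of the zigzag, and of some cycles. It satisfies
\begin{equation}\label{enom}
\beta\cE(\omega)+\lambda|\omega|\le\beta e_1N+\lambda N^2+\sum_{\text{kept}}U_{v,\Gamma}.
\end{equation}
Let $W^+$ be the union of $W$ and of the sets $(\bar\Gamma+v)\cap T_v$ over all present cut pairs. It is disjoint from the inserted hulls. Thus $\omega$ agrees with $\sigma^1$ on the edges of $Q_1(x)$ for every $x\in W^+$. A \emph{switch} is an even plaquette with a corner in $W^+$. Every switch can be flipped. We say that it \emph{links} the components of $\omega$ containing its two vertical edges.

\begin{lemma}\label{conn}
Every component of $\omega$ meets $W^+$, and any two components are joined by a chain of links.
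\end{lemma}
\begin{proof}
Say that two occupied vertices are equivalent if their components are equal or joined by a chain of links. Two $*$-neighbours $x,x'\in W^+$ are equivalent. Indeed, either they lie on the same vertical strand, or one of the two plaquettes between their columns with a corner at $x$ is a switch.

Let $O$ be a connected component of $\Lambda\setminus W^+$. Its neighbours lie in $W^+$. By \eqref{deep}, $O\subset T_v$ for some $v$. Every hull of an outermost contour of $\sigma_v$ that meets $O$ has been inserted, so $\omega$ and $\sigma_v$ agree on the edges touching $O$. Each neighbour of $O$ is adjacent either to an inserted hull of $\sigma_v$ or to a vertex outside all hulls of $\sigma_v$. In both cases it is occupied in $\sigma_v$.

Take two vertices among the occupied vertices of $O$ and the neighbours of $O$. They are joined by a path in the connected graph $G(\sigma_v,D+v)$. The edges of this path that touch $O$ are edges of $\omega$. Each portion of the path outside $O$ joins two neighbours of $O$ within one $*$-component of $O^c$. By \eqref{topo}, these two neighbours are $*$-connected in $W^+$, hence equivalent. So all the occupied vertices of $O$ and all its neighbours are equivalent, and no component of $\omega$ is contained in $O$.

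A lattice path in $\Lambda''$ alternates between $W^+$ and such sets $O$. Therefore all the occupied vertices of $\Lambda''$ are equivalent. Finally, every vertex of $\Lambda'\setminus\Lambda''$ is joined in $\omega$ to $\Lambda''\setminus\Lambda\subset W$.
\end{proof}

We will need to count components. The maximal vertical segments of $W$ have length at least $M$, so at most $|W|/M$ components meet $W$. Any other component meets $(\bar\Gamma+v)\cap T_v$ for some present cut pair. By \eqref{deep}, it then goes straight up until it reaches a top vertex of this hull, which belongs to $\Gamma+v$. Hence
\begin{equation}\label{count}
\text{at most }\ \mathsf k:=\sum_{\text{cut}}|\Gamma|\,Y_{v,\Gamma}\ \text{ components do not meet }W .
\end{equation}

\subsubsection*{Step 3: sewing}
Take $s\in S$ and two adjacent columns that meet $Q_r(s)\cap\Lambda''$. The associated \emph{slot} is the set of the $M$ even plaquettes between these columns whose corners are within vertical distance $M$ of $s$. All of them are switches, and they link the same components.

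We choose a spanning tree on the set of components by a deterministic rule. First we take a maximal forest using slots, say $k_1$ of them. Then we complete it with $k_2$ single switches, which is possible by Lemma \ref{conn}. After the first stage, each set $Q_r(s)\cap\Lambda''$ lies in a single tree of the forest, and it has at least $M^2$ vertices. With \eqref{count}, this gives
\begin{equation}\label{k2}
k_2\le|W|/M^2+\mathsf k,\qquad k_1+k_2\le|W|/M+\mathsf k .
\end{equation}
The chosen slots and switches are disjoint, because they link different pairs of components.

Now flip the $k_2$ switches and one uniformly chosen plaquette in each of the $k_1$ slots. By Section \ref{flips}, the result is a single walk $w\in\cW_N$. It has the same vertices as $\omega$, and $\cE(w)\le\cE(\omega)+e_0(k_1+k_2)$.

Let $\mathbf Y$ be the family of indicators $Y_{v,\Gamma}$ of the cut pairs, and $\mathbf X$ the family of variables $X_{v,\Gamma}$ of the kept pairs. Given $\mathbf Y$, we know $W^+$, so we recover $\omega$ from $w$ by undoing the flipped switches. We then know $\mathbf X$ and the choices made in the slots. Writing $E$ for the expectation at fixed geometry, we deduce that
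\[\Ent(w)\ge\Ent(\mathbf X\mid\mathbf Y)+E[k_1]\log M\ge\Ent(\mathbf X)-\sum_{\text{cut}}\Ent(Y_\Gamma)+E[k_1]\log M .\]
Since $\log M\ge\beta e_0$, \emph{the entropy of the slots pays for their energy}. Combining this with \eqref{shearer}, \eqref{enom} and \eqref{k2}, we get
\begin{equation}\label{score}
\Ent(w)-E\big[\beta\cE(w)+\lambda|w|\big]\ge\sum_{\text{kept}}\varphi_\Gamma-\sum_{\text{cut}}\chi_\Gamma-\frac{\beta e_0|W|}{M^2}-\lambda N^2-\beta e_1N .
\end{equation}

\subsubsection*{Step 4: averaging over the geometry}
For each $\Gamma\in\cG$, the expected number of rooted pairs $(v,\Gamma)$ is $|\Lambda|/|D|$. By \eqref{sumphi},
\begin{equation}\label{gain}
\bE\sum_{\text{rooted}}\varphi_\Gamma\ge KM\fn(D)\frac{|\Lambda|}{|D|}+\lambda|\Lambda| .
\end{equation}
Call a pair \emph{lost} if it is rooted but not kept. We claim that
\begin{equation}\label{lost}
\bE\Big[\sum_{\text{lost}}\varphi_\Gamma+\sum_{\text{cut}}\chi_\Gamma\Big]\le C\gep\,\bE|W| .
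\end{equation}

Consider a rooted pair with $\Gamma$ small, and condition on the ranks. Let $t$ be the distance from $\bar\Gamma+v$ to $S$. The pair is lost if and only if $r\ge t$, and it can be cut only if $t\le r<t+|\Gamma|$. By the lack of memory of the geometric law,
\[\bP(t\le r<t+|\Gamma|)\le\frac{|\Gamma|}{M}\,\bP(r\ge t).\]
By Lemma \ref{loss}, the expected contribution of this pair to \eqref{lost} is at most $u(\Gamma)\,\bP(r\ge t)$. A pair with $\Gamma$ large contributes at most $2u(\Gamma)$ when it is lost or cut, and nothing otherwise.

In all these cases the hull meets $W$. Among the translates of a given contour, at most $|\bar\Gamma||W|$ have a hull that meets $W$. Each of them arises from at most $|\bar\Gamma|$ lost or cut pairs, since $v$ must own one of the vertices of the hull. As $|\bar\Gamma|^2\le|\Gamma|^4$, Lemma \ref{loss} gives \eqref{lost}.

We have $\beta e_0/M^2\le\gep$ and $\lambda(N^2-|\Lambda|)\le C\gep MN\le CN$. So by \eqref{EW}, \eqref{gain} and \eqref{lost}, the average of the right hand side of \eqref{score} is at least
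\begin{equation}\label{choice}
(K-C)\,M\fn(D)\frac{|\Lambda|}{|D|}-\beta e_1N-CN .
\end{equation}
The constant $C$ does not depend on $K$. We now fix $K$ larger than it, and drop the first term.

It remains to estimate $\Delta(w)$. The zigzag has $N^2-N$ vertical steps. An insertion removes at most $|\bar\Gamma|$ of them, and a flip removes two. By \eqref{k2},
\[E[\Delta(w)]\le N+\sum_{\text{kept}}|\bar\Gamma|\,p_\Gamma+\frac{2N^2}{M}+2\sum_{\text{cut}}|\Gamma|\,p_\Gamma .\]
Kept pairs and small cut pairs are rooted, so Lemma \ref{min}(2) bounds their average contribution by $CN^2/\sqrt\beta$. Large cut pairs contribute at most $C\gep N^2$, by the count used for \eqref{lost}. Hence $\gamma\,\bE E[\Delta(w)]\le C\beta^{3/4}N$ for $N\ge N_0(\beta)$, where $N_0$ depends neither on $D$ nor on $\lambda$.

For each geometry, \eqref{gibbs} bounds the logarithm of the sum in Proposition \ref{sq} from below by $\Ent(w)-E[\beta\cE(w)+\lambda|w|+\gamma\Delta(w)]$. Averaging over the geometry completes the proof.\qed

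\subsection{From squares to a prescribed length}\label{len}
The sum in Proposition \ref{sq} is finite, so we may let $\lambda$ increase to $\lambda_*$. The bound \eqref{upz} relies only on Proposition \ref{up}. It shows that $e^{-\lambda_*L}\widetilde Z_{L,\beta}$ is bounded in $L$. The walks with $\Delta>\beta^{-1/5}N^2$ thus contribute $O(N^2e^{-\beta^{21/20}N})$, which is negligible.

The remaining walks take at most $N^2$ different lengths. So for $N$ large there is a length $L_N\in[(1-\beta^{-1/5})N^2,N^2]$ such that
\begin{equation}\label{onelen}
\sum e^{-\beta\cE(w)}\ge\exp\big(\lambda_*L_N-\beta e_1N-C\beta^{3/4}N\big),
\end{equation}
where the sum runs over the $L_N$-step walks of $\cW_N$ with $\Nh\le\beta^{-1/5}N^2$. For the compact chain, $L_N=N^2-1$ and Proposition \ref{low} is proved.

For the free chain, let $N_1$ be the largest odd integer with $N_1^2\le L$. If $L$ exceeds a threshold depending only on $\beta$, then $0\le L-L_{N_1}\le2\beta^{-1/5}L$. Repeat this with the remaining length until it falls below the threshold. We obtain $O(\log L)$ odd integers $N_j$, with
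\[\sum_jN_j\le(1+C\beta^{-1/10})\sqrt L\qquad\text{and}\qquad\sum_jN_j^2\le2L .\]
When $N$ is odd, the walks of $\cW_N$ go from the lower left to the upper right corner. We can therefore concatenate walks counted by \eqref{onelen} for $N_1,N_2,\dots$, and finish with a vertical segment of bounded length. The result is self-avoiding, has $L$ steps, and determines the pieces. It has at most $2\beta^{-1/5}L$ horizontal steps, and each junction adds at most $J_b$ to the energy. Multiplying the bounds \eqref{onelen} proves Proposition \ref{low}.\qed

\end{document}
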